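# Barbell families and the space of negatively curved metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed negatively curved manifold of dimension $n\ge4$. We prove that the space of negatively curved metrics on $M$ is never contractible: infinitely many of its homotopy groups have infinite rank. For $n=4$ it has infinitely many components, and all its homotopy groups have infinite rank. The same conclusions hold for $\mathrm{Diff}(M)$ and $\mathrm{Homeo}(M)$. The classes come from multi-parameter families of barbells, which we detect by scanning and a Kontsevich-type integral defined for homeomorphisms.

## 1. Introduction

For a closed connected smooth $n$-manifold $M$, let $\mathcal M(M)$ be the space of metrics of negative sectional curvature, with the $C^\infty$ topology. For surfaces it is empty or contractible. Burns and Katok [BK, Question 7.1] asked whether it is always path connected. More generally, one asks whether it can be contractible in higher dimensions.

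Put $V=S^1\times D^{n-1}$. We write $\mathrm{Diff}_\partial$ for diffeomorphisms that are the identity near the boundary, and $\mathrm{Homeo}_\partial$ for homeomorphisms that fix the boundary pointwise. We write $\mathbb Z^\infty$ for the free abelian group of countably infinite rank.

### Previous results

* Farrell and Ontaneda [FO] proved that $\mathcal M(M)$, if nonempty, has infinitely many components when $n\ge10$. They also found infinitely generated torsion in some homotopy groups of degree small compared with $n$.
* Bustamante, Farrell and Jiang [BFJ] found nonzero rational homotopy groups of $\mathcal M(M)$ in high dimensions, within the Igusa stable range (degrees up to about $n/3$).
* Budney and Gabai [BG1] and Watanabe [Wa] proved that $\pi_{n-4}\mathrm{Diff}_\partial(V)$ is infinitely generated. Budney and Gabai [BG2] extended this to $\pi_{n-4}\mathrm{Homeo}_\partial(V)$, and to $\pi_{n-4}$ of the automorphism groups of hyperbolic manifolds. Niu [N2] extended their $\pi_0$ result to oriented negatively curved 4-manifolds.
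* For $n\ge6$, Lobo Fernandes and Muñoz-Echániz [LM] computed the rational homotopy groups of the automorphism groups of $V$ in degrees up to about $n$. Irikura [Ir] has proved infinite-dimensionality results for the related spaces of smooth long knots of codimension two.

### New results

Throughout, $n\ge4$, $k\ge1$ and
$$m=k(n-3)-1 .$$
For $n=4$, the degree $m$ is an arbitrary nonnegative integer.

**Theorem A.** *Let $M$ be a closed connected $n$-manifold and let $g_0\in\mathcal M(M)$.*

1. *If $m\ge1$, then $\pi_m(\mathcal M(M),g_0)$ contains $\mathbb Z^\infty$. If $n=4$, then $\mathcal M(M)$ also has infinitely many path components.*
2. *The group $\pi_m\mathrm{Diff}(M)$ contains a subgroup $\mathbb Z^\infty$ that injects into $\pi_m\mathrm{Homeo}(M)$.*

**Theorem B.** *The group $\pi_m\mathrm{Diff}_\partial(V)$ contains a subgroup $\mathbb Z^\infty$ that injects into $\pi_m\mathrm{Homeo}(V)$. Here the homeomorphisms need not fix the boundary.*

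Theorem A(1) answers the Burns–Katok question negatively in dimension 4. It shows that $\mathcal M(M)$ is not contractible in the dimensions $4\le n\le 9$ left open by [FO]. In every dimension $n\ge 4$ it gives infinite rank in infinitely many degrees. We do not decide connectivity for $5\le n\le9$.

Theorems A(2) and B extend the results of [BG2, N2] from $k=1$ to all $k$. In particular, every homotopy group of $\mathrm{Homeo}(S^1\times D^3)$, and of the homeomorphism group of a closed hyperbolic 4-manifold, has infinite rank. What Theorem B says about the smooth group $\mathrm{Diff}_\partial(V)$ alone may overlap with [Ir], and we claim no priority for that consequence.

### Method

We start from Niu's computation [N1] of the Budney–Gabai invariant $W_3$. One scans a barbell diffeomorphism along a disc and splits the result into one term for each point where the bar meets the disc. Each term is evaluated by counting pairs of points that line up after a deck translation.

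We apply this idea to families of barbells whose bar spins around itself in $k-1$ places. We replace $W_3$ by an invariant that counts $k+1$ such pairs. It is a variant of Kontsevich's integral [Ko], summed over non-crossing chord diagrams as in the leading term of the $\mathfrak{gl}_N$ weight system. It uses only *positive* deck translations. This is why it needs no smoothness and allows the boundary to move. The passage from $V$ to $M$ uses the compactified cyclic cover, an idea of Farrell and Jones developed in [FO] and used in [BG2, N2].

**Notation.** Put $j=k+1$ and $d=j(n-3)=m+n-2$. Write points of $\mathbb R^n$ as $(x,h,v)$, with $x,h\in\mathbb R$ and $v=(v',z)\in\mathbb R^{n-4}\times\mathbb C$. We use the linear projections
$$w=(x,h)\in\mathbb R^2,\qquad y=(x,h,v')\in\mathbb R^{n-2},\qquad z\in\mathbb C .$$
Put $e=(1,0,0)$ and $p=(0,1,0)$. Let
$$\widetilde V=\{h^2+|v|^2\le1\},\qquad V=\widetilde V/\mathbb Ze,\qquad D=\widetilde V\cap\{x=0\}.$$

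## 2. An integral for families of loops

Let $\mathcal L$ be the space of continuous loops $\gamma:[0,1]\to\mathbb R^n$ based at $p$ such that:

* **(L1)** $\gamma(t)\ne\gamma(s)+Ae$ for all $s\le t$ and all integers $A\ge1$;
* **(L2)** $w(\gamma(s))\ne(A,1)$ for all $s$ and all integers $A\neq0$.

For loops in $\widetilde V$, (L1) implies (L2), because $p+Ae$ is the only point of $\widetilde V$ with $w=(A,1)$. In particular:

> $(*)$ If a subset of $\widetilde V$ projects injectively to $V$, then every loop in it based at $p$ belongs to $\mathcal L$.

The space $\mathcal L$ is open in an affine Banach space in which smooth loops are dense. So its homology can be computed with simplices that are smooth as maps $\Delta\times[0,1]\to\mathbb R^n$.

Fix positive integers $a=(a_1,\dots,a_j)$. We construct a homomorphism $I_a:H_d(\mathcal L)\to\mathbb C$.

A *chord system* is a list of intervals $[s_i,t_i]\subset(0,1)$, $1\le i\le j$, with $2j$ distinct endpoints, such that any two are nested or disjoint. Chord systems form a finite union of open simplices $C\subset\mathbb R^{2j}$. Orient them by $ds_1\,dt_1\cdots ds_j\,dt_j$.

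On a given $C$, write $l\preceq i$ if the $l$-th interval is contained in the $i$-th, allowing $l=i$. For a loop $\gamma$, define $c_i$, $b_i$ and $A_i$ on $\overline C$ by
$$c_i=\gamma(t_i)-\gamma(s_i)=\sum_{l\preceq i}b_l,\qquad A_i=\sum_{l\preceq i}a_l .$$
For smooth $\gamma$ we have $b_i=\int_{R_i}d\gamma$, where $R_i$ is the $i$-th interval with the smaller intervals inside it removed.

Given finitely many smooth simplices in $\mathcal L$, choose $\delta>0$ so that the two sides in (L1) and (L2) always differ by at least $\delta$. Let $U\subset(\mathbb R^{n-2})^j$ be an open ball of radius less than $\delta/2j$ centred at $(y(a_1e),\dots,y(a_je))$. For one of these simplices $F:\Delta\to\mathcal L$, and a form $\mu$ with compact support in $U$, put
$$K(F,\mu)=\sum_C\int_{\Delta\times C}(yb_1,\dots,yb_j)^*\mu\wedge Z,\qquad Z=\bigwedge_{i=1}^j\frac{dz(c_i)}{2\pi\sqrt{-1}\,z(c_i)} .$$
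On the support of the pulled-back form we have
$$|y(c_i-A_ie)|<\delta/2\quad\text{for all } i.\tag{1}$$
By (L1) this forces $|z(c_i)|\ge\delta/2$. So the integrand is smooth on $\Delta\times\overline C$.

**Lemma 2.1.** $K(F,d\mu)=K(\partial F,\mu)$.

*Proof.* Since $Z$ is closed, by Stokes' theorem it suffices to show that the integrals over $\Delta\times\partial C$ sum to zero. There are three kinds of facet.

(a) *$s_i=0$ or $t_i=1$.* Then (1) contradicts (L2), so the integrand vanishes.

(b) *$s_i=t_i$.* Then $c_i=0$, which contradicts (1).

(c) *Endpoints of two different intervals meet.* These facets come in triples. For points $r_1<r_2<r_3$, with the other intervals fixed, a triple is given by $\eta=0$ in the following three simplices.

| | $[s_i,t_i]$ | $[s_l,t_l]$ | $ds_i\,dt_i\,ds_l\,dt_l$ |
|---|---|---|---|
| $C_1$ | $[r_1,r_2]$ | $[r_2+\eta,r_3]$ | $+\,d\eta\,dr_1dr_2dr_3$ |
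| $C_2$ | $[r_1,r_3+\eta]$ | $[r_2,r_3]$ | $-\,d\eta\,dr_1dr_2dr_3$ |
| $C_3$ | $[r_1,r_2]$ | $[r_1-\eta,r_3]$ | $-\,d\eta\,dr_1dr_2dr_3$ |

In each row, every other interval must have both ends in $(r_1,r_2)$, both in $(r_2,r_3)$, or both outside $[r_1,r_3]$. So the three facets have the same parameter domain. Every facet of kind (c) lies in exactly one triple.

At $\eta=0$ the sets $R_1,\dots,R_j$ agree in the three rows, up to endpoints. Hence the three pullbacks of $\mu$ agree. The forms $Z$ differ only in the factors $i$ and $l$. Put $z_1=z(\gamma(r_2)-\gamma(r_1))$ and $z_2=z(\gamma(r_3)-\gamma(r_2))$. The three contributions cancel by Arnold's identity
$$\frac{dz_1}{z_1}\wedge\frac{dz_2}{z_2}-\frac{d(z_1+z_2)}{z_1+z_2}\wedge\frac{dz_2}{z_2}-\frac{dz_1}{z_1}\wedge\frac{d(z_1+z_2)}{z_1+z_2}=0 .\qquad\square$$

For a smooth $d$-cycle $F$, define $I_a(F)=K(F,\mu)$, where $\mu$ has top degree and integral 1. Two choices of $\mu$ differ by the differential of a form with compact support in $U$. So Lemma 2.1 shows that $I_a(F)$ is independent of $\mu$ and $U$, and that it vanishes on boundaries. This defines $I_a$. By (1):

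> $(**)$ On any fixed homology class, $I_a$ vanishes whenever $a_1$ is large enough.

We next compute $I_a$ on families whose projection under $w$ is constant. Let $B$ be a closed oriented $d$-manifold, and let $\gamma_u(s)=(w(s),v_u(s))$, $u\in B$, be a smooth family in $\mathcal L$.

A *crossing of winding $A$* is a pair $\chi=(s,t)$ with $s<t$ and $w(t)-w(s)=(A,0)$, where $A\ge1$ is an integer. By (L1), the map $u\mapsto v_u(t)-v_u(s)$ takes values in $\mathbb R^{n-2}\setminus0$. Let $\xi(\chi)\in H^{n-3}(B)$ be the pullback of the generator under this map. Call a list of crossings $(\chi_1,\dots,\chi_j)$ *admissible* if it is a chord system and each $\chi_i$ has winding $A_i$.

**Lemma 2.2.** *Suppose that $w'(s)$ and $w'(t)$ are linearly independent at every crossing. Suppose also that the image of $w$ meets each coset of $\mathbb Z\times0$ in at most two points. Then*
$$I_a(\gamma_*[B])=\sum_{\text{admissible}}\pm\langle\xi(\chi_1)\cdots\xi(\chi_j),[B]\rangle .$$

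*Proof.* There are finitely many crossings. Consider the solutions in $\overline C$ of the equations $w(b_i)=(a_i,0)$, or equivalently $w(c_i)=(A_i,0)$.

No solution lies on a closed facet of kind (a) or (b). On a closed facet of kind (c), a solution would give three distinct points $w(r_1),w(r_2),w(r_3)$ in one coset. So the solutions are exactly the admissible lists.

For small $U$, the integrand is therefore supported in sets $B\times O$, where $O$ is a small neighbourhood of an admissible list. The functions $w(c_i)$ are coordinates on $O$. On $B\times O$ the integrand is $(yc_1,\dots,yc_j)^*\mu'\wedge Z$, where $\mu'$ is a top-degree form of integral $\pm1$ supported near $(y(A_ie))_i$.

By Stokes' theorem we may replace $\mu'$, up to sign, by a product of bump forms of integral 1. We take one in each variable $w(c_i)$, and one, say $\alpha(v')$, in each variable $v'(c_i)$. For $n=4$, take $\alpha=1$. The closed form $\alpha(v')\wedge dz/(2\pi\sqrt{-1}\,z)$ represents a generator of $H^{n-3}(\{|v|>\delta/2\})$. Integrating first over $B$ and then over $O$ gives the stated term. $\square$

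## 3. Scanning

Let $Q$ be the unit disc in $\mathbb R^{n-2}$. For $q\in Q$ put $q^\pm=(0,\pm\sqrt{1-|q|^2},q)\in\partial D$. Define a loop $\sigma_q$ in $D$ as follows. Go from $p=0^+$ to $q^+$ through the points $(tq)^+$, and then straight down to $q^-$. Continue to $0^-$ through the points $(tq)^-$, and return to $p$ along a fixed great semicircle. If $q\in\partial Q$, then $\sigma_q$ lies in $\partial D$.

Let $G=\mathrm{Homeo}_\partial(V)$. Each $\phi\in G$ has a unique lift $\tilde\phi$ fixing $\partial\widetilde V$, and $\tilde\phi\sigma_q\in\mathcal L$ by $(*)$. For a closed oriented $m$-manifold $B$, a map $\Phi:B\to G$ thus gives a map of pairs
$$(B\times Q,\;B\times\partial Q)\to(\mathcal L,\Omega D),\qquad(u,q)\mapsto\widetilde\Phi_u\sigma_q .$$
Since $\Omega D$ is contractible, $H_d(\mathcal L,\Omega D)=H_d(\mathcal L)$. Let $J_a(\Phi)$ be the value of $I_a$ on the image of the fundamental class. It depends only on $\Phi_*[B]\in H_m(G)$.

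**Lemma 3.1.** *For the pointwise product of $\Phi,\Psi:B\to G$, we have $J_a(\Phi\Psi)=J_a(\Phi)+J_a(\Psi)$.*

*Proof.* Conjugate by paths of affine contractions of $D^{n-1}$, extending by the identity. This homotopes $\Phi$ and $\Psi$ to families supported in $S^1\times D_1$ and $S^1\times D_2$. Here $D_1$ and $D_2$ are small interior balls whose $v$-projections $Q_1$ and $Q_2$ are disjoint.

The scan of $\Phi\Psi$ then agrees with that of $\Phi$ over $Q_1$ and with that of $\Psi$ over $Q_2$. Elsewhere it lies in $\Omega D$. $\square$

In particular, $J_a$ defines a homomorphism $\pi_mG\to\mathbb C$, also for $m=0$. The same shrinking shows that $\pi_0\mathrm{Diff}_\partial(V)$ is abelian.

## 4. Families of barbells

### 4.1 The barbell

In the hyperplane $\{h=0\}$, take two disjoint round $(n-2)$-spheres $S_L,S_R$ of radius $\rho$, centred on the $x$-axis with $S_L$ on the left. Let $\Sigma$ be their union with the segment of the axis between them, called the *bar*.

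Let $P$ be a thin regular neighbourhood of $\Sigma$ in the hyperplane. Along the bar, away from its ends, we take $P$ to be the tube $|v|\le\kappa$. Then $P$ is an $(n-1)$-ball with the interiors of two balls $B_L,B_R$ removed. Let $\iota_L,\iota_R\in\pi_{n-2}(P)$ be the classes of the two spheres.

Put $N=P\times[-\kappa,\kappa]$, where the second factor is the $h$-direction. Let $P_r\subset P$ and $N_r\subset N$ be the slices of the tube at $x=r$.

The next lemma is a form of the barbell construction in [BG2, §2]. We include a proof.

**Lemma 4.1.** *There is a map $g:(I^{n-3},\partial I^{n-3})\to(\mathrm{Diff}_\partial(P),\mathrm{id})$ with the following property. For each slice $P_r$, the evaluation $I^{n-3}\times P_r\to P$ represents the Whitehead product $\pm[\iota_L,\iota_R]$ in $\pi_{2n-5}(P,P_r)=\pi_{2n-5}(P)$.*

*Proof.* Let $P^+=P\cup B_L\cong S^{n-2}\times I$, and let $o_L$ be the centre of $B_L$. Since $P^+$ is parallelizable, there is a based $S^{n-2}$-family of embeddings of $B_L$ in $P^+$ whose centres represent a generator of $\pi_{n-2}(P^+)$.

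Apply isotopy extension and take inverses. This gives $g^+:I^{n-2}\to\mathrm{Diff}_\partial(P^+)$ such that $u\mapsto(g^+_u)^{-1}(o_L)$ is that generator. The map $g^+$ is the identity on all faces but one. On the remaining face it fixes a neighbourhood of $B_L$, and there it defines $g$.

Choose an arc $\omega\subset P$ that runs from the outer boundary of $P$ to $\partial B_R$ and lies to the right of $P_r$. The arcs $g_u\omega$ sweep out a class $\zeta\in\pi_{n-2}(P)$. The arcs $g^+_u\omega$ give a null-homotopy of $\zeta$ in $P^+$. Its degree over $o_L$ is, up to sign, the intersection number of $u\mapsto(g_u^+)^{-1}(o_L)$ with $\omega$. This number is $\pm1$, so $\zeta=\pm\iota_L$.

Close up $P_r$ to a sphere by adding the part of the outer boundary on its right. This sphere is based homotopic to $\partial B_R$ with the whisker $\omega$. The family $g$ fixes $\partial B_R$ and moves the whisker by $\zeta$. So the class in question is the image of $\zeta$ under the boundary map of the evaluation fibration $\mathrm{Map}(S^{n-2},P)\to P$ at $\pm\iota_R$. By Whitehead's theorem [Wh], that boundary map is $\pm[\,\cdot\,,\iota_R]$. $\square$

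Take $g$ smooth and equal to the identity near $\partial I^{n-3}$. Write $I^{n-3}=I^{n-4}\times[-\kappa,\kappa]$, and let $\beta_\theta$ act on $P\times\{h\}$ by $g_{(\theta,h)}$. This defines a based map
$$\beta:S^{n-4}=I^{n-4}/\partial I^{n-4}\to\mathrm{Diff}_\partial(N).$$

Let $o=(r,0,0)$. Apply $\beta_\theta$ to the segments of $N_r$ in the $h$-direction, and join their ends to $o$ by straight segments. This gives a class
$$\mathfrak m_r\in H_{2n-6}(\Omega_oN,\Omega_oN_r)=H_{2n-6}(\Omega_oN).$$
By Lemma 4.1, it is the Hurewicz image of the adjoint of $\pm[\iota_L,\iota_R]$. Samelson's theorem [Sa] identifies this with a graded commutator for the Pontryagin product:
$$\mathfrak m_r=\pm\lambda_L\lambda_R\pm\lambda_R\lambda_L .\tag{2}$$
Here $\lambda_L,\lambda_R:S^{n-3}\to\Omega_oN$ are adjoint to $\iota_L,\iota_R$.

We use the following representatives. Each sphere has two poles on the $x$-axis, and its meridians are indexed by $v/|v|\in S^{n-3}$.

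* The loop $\lambda_L(u)$ runs left along the bar and a fixed meridian to the far pole of $S_L$. It returns along the meridian $u$ and the bar.
* The loop $\lambda_R(u)$ runs right along the bar and the meridian $u$ to the far pole of $S_R$. It returns along a fixed meridian and the bar.

In both cases the variable meridian is traversed from left to right.

### 4.2 The embeddings

Call $a$ *good* if its entries are distinct, they all lie in some interval $[R,2R)$, and $|a|=\sum a_i$ is odd. There are good tuples with $R$ arbitrarily large. Fix a good $a$, and put
$$x_i^-=a_1+\dots+a_{i-1}+\frac{i}{j+1},\qquad x_i^+=x_i^-+a_i .$$
Then $x_1^-<x_1^+<x_2^-<\dots<x_j^+$. The integers in $[x_1^-,x_j^+]$ are $1,\dots,|a|$, and **each of them lies in some interval $(x_i^-,x_i^+)$.**

Choose a closed interval $W\subset(0,|a|+1)$ with all the $x_i^\pm$ in its interior. Choose a smooth function $f:W\to(-\frac14,\frac14)$ such that the curve $x\mapsto(x\bmod1,f(x))$ has these properties:

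* its only multiple points are finitely many transverse double points;
* no double point has integer $x$;
* each pair $\{x_i^-,x_i^+\}$ is a double point, which we call *active*.

This is possible because the $x_i^-$ have distinct nonzero fractional parts. One prescribes $f$ near the $x_i^\pm$ and takes it generic elsewhere.

Choose $\rho<\frac18$ so small that the closed $2\rho$-neighbourhoods of the $x_i^\pm$ are disjoint, lie in $W$, and contain no integer and no parameter of an inactive double point. Choose a smooth $v^0:W\to\mathbb R^{n-2}$, with $|v^0|<\frac14$, that vanishes on these neighbourhoods. We also require $v^0$ to be injective on the finite set consisting of the integers in $W$ and the parameters of the inactive double points.

Let $\varphi_i:W\to[0,1]$ be a bump function supported within $\rho$ of $x_i^+$, with $\varphi_i(x_i^+)=1$. For $u=(u_2,\dots,u_{j-1})\in T=(S^{n-3})^{k-1}$, define the shear
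$$E_u(x,h,v)=\Big(x,\;h+f(x),\;v+v^0(x)+\rho\sum_{i=2}^{j-1}\varphi_i(x)u_i\Big).$$

Centre $S_L$ at $x_1^-$ and $S_R$ at $x_j^+$. Then the composite of $E_u$ with the projection to $V$ is injective on $\Sigma$. Indeed, two points could be identified only over a double point. At an inactive double point $v^0$ separates them. At an active one their $v$-coordinates differ by a vector of length $\rho$.

By compactness, for $N$ thin enough these composites are embeddings $\bar E_u:N\to V$ for all $u\in T$, with image in $\{|h|<\frac12,\ |v|<\frac12\}$. We may also assume that the discs
$$Q_r=\{q:|q-v^0(r)|\le\kappa\},\qquad r=1,\dots,|a|,$$
are disjoint. Extending by the identity, define
$$\Phi_a:T\times S^{n-4}\to\mathrm{Diff}_\partial(V),\qquad\Phi_a(u,\theta)=\bar E_u\,\beta_\theta\,\bar E_u^{-1}.$$
The parameter space has dimension $(k-1)(n-3)+n-4=m$.

### 4.3 The computation

**Proposition 4.2.** *$J_a(\Phi_a)$ is an odd integer.*

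*Proof.* **Step 1: localization.** The translates of $E_u(N)$ meet $D$ in the boxes $E_u(N_r)-re$, for $r=1,\dots,|a|$. These boxes do not depend on $u$, and they lie over the disjoint discs $Q_r$. If $q$ is not in the interior of some $Q_r$, the scanned loop is $\sigma_q\in\Omega D$. So $J_a(\Phi_a)$ is a sum of $|a|$ terms, one for each $r$. Since $|a|$ is odd, it suffices to show that each term is $\pm1$.

Fix $r$. For $q\in Q_r$, the scanned loop consists of an initial part of $\sigma_q$, a path in $E_u(N)-re$, and a final part of $\sigma_q$. At the two junctions, insert paths to the centre of the box and back. Then contract $Q_r$ to its centre in the initial and final parts.

During this homotopy the loops stay in
$$(E_u(N)-re)\ \cup\ \partial D\ \cup\ (D\cap\{v\in Q_r\}).$$
This set projects injectively to $V$, so the loops stay in $\mathcal L$ by $(*)$. The loops over $\partial Q_r$ stay in $\Omega D$. Hence the $r$-th term is $\pm I_a(\Gamma_*([T]\times\mathfrak m_r))$, where
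$$\Gamma:T\times\Omega_oN\to\mathcal L,\qquad\Gamma(u,\lambda)=\sigma'\cdot(E_u\lambda-re)\cdot\sigma'' .$$
Here $\sigma'$ and $\sigma''$ are the parts of $\sigma_{v^0(r)}$ before and after the centre of the box.

By (2), it remains to evaluate $I_a$ on the two families
$$\gamma^{LR}=\Gamma\big(u,\lambda_L(u_1)\lambda_R(u_j)\big),\qquad\gamma^{RL}=\Gamma\big(u,\lambda_R(u_j)\lambda_L(u_1)\big).$$
Both are parametrized by $(u_1,\dots,u_j)\in(S^{n-3})^j$.

**Step 2: the crossings.** In both families the $w$-projection is independent of the parameters. It runs along the line $x=0$ and along the translated graph of $f$. Parametrize the loops smoothly, so that the projection has zero speed only at corners and turning points of the loop. None of these points belongs to a crossing. The conditions on $f$ now give the hypotheses of Lemma 2.2.

At a crossing that involves the line $x=0$, or lies over an inactive double point, the difference of $v$-coordinates is constant. So $\xi=0$ there.

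A crossing over the $i$-th active double point consists of a passage through $x_i^-$ and a later passage through $x_i^+$. Its winding is $a_i$. Let $\xi_i\in H^{n-3}((S^{n-3})^j)$ be the generator from the $i$-th factor. The class of such a crossing is as follows.

* For $1<i<j$, it is $\pm\xi_i$.
* For $i=1$, it is $\pm\xi_1$ if the passage through $x_1^-$ is rightward, and 0 otherwise.
* For $i=j$, it is $\pm\xi_j$ if the passage through $x_j^+$ is rightward, and 0 otherwise.

Consider an admissible list in which all the classes are nonzero. Each $A_i=\sum_{l\preceq i}a_l$ is then an entry of $a$. Since $a$ is good, this sum has only one term, and $\chi_i$ lies over the $i$-th active double point.

So the nonzero terms in Lemma 2.2 correspond to choices of **pairwise disjoint** intervals $[s_i,t_i]$ with the following properties. The loop passes $x_i^-$ at time $s_i$ and $x_i^+$ at time $t_i$, and it moves rightward at $s_1$ and at $t_j$. Each such choice contributes $\pm1$.

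**Step 3: the count.** Choose $i$ with $x_i^-<r<x_i^+$. In $\gamma^{RL}$, every passage through $x_i^+$ precedes every passage through $x_i^-$. So there is no choice of intervals, and $I_a(\gamma^{RL})=0$.

Inside the barbell, $\gamma^{LR}$ makes three strokes: left, right, left. The times $s_1$ and $t_j$ lie on the middle stroke, and no interval $[s_i,t_i]$ lies within a leftward stroke. If some $s_i$ were on the first stroke, then $[s_i,t_i]$ would contain $s_1$. If some $t_i$ were on the last stroke, then $[s_i,t_i]$ would contain $t_j$. Both contradict disjointness.

So all the endpoints lie on the middle stroke. There is exactly one such choice, and its intervals are disjoint. Hence $I_a(\gamma^{LR})=\pm1$. $\square$

**Corollary 4.3.** *There is a subgroup $\Lambda\cong\mathbb Z^\infty$ of $\pi_m\mathrm{Diff}_\partial(V)$ such that each nonzero element of $\Lambda$ is detected by some $J_a$.*

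*Proof.* We first make $\Phi_a$ spherical. Let $\mathrm{pr}_i$ be the self-map of $T\times S^{n-4}$ that replaces $u_i$ by a base point. It kills the fundamental class. So by Lemma 3.1, replacing a family $\Phi$ by $\Phi\cdot(\Phi\circ\mathrm{pr}_i)^{-1}$ does not change $J_a$.

Do this for $i=2,\dots,j-1$ in turn, starting with $\Phi_a$. The resulting family is the identity whenever some coordinate is the base point. It therefore descends to the smash product $S^m$. This gives $\phi_a\in\pi_m\mathrm{Diff}_\partial(V)$ with $J_a(\phi_a)\ne0$.

By $(**)$, we can choose good tuples $a^{(1)},a^{(2)},\dots$ such that $J_{a^{(i)}}(\phi_{a^{(l)}})=0$ whenever $l<i$. A nontrivial linear combination of the $\phi_{a^{(l)}}$ is then detected by $J_{a^{(i)}}$, where $i$ is the largest index that occurs. $\square$

## 5. Letting the boundary move

Let $H_p\subset\mathrm{Homeo}(V)$ be the stabilizer of the image of $p$.

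**Proposition 5.1.** *Every $J_a$ vanishes on the kernel of $\pi_mG\to\pi_mH_p$.*

*Proof.* Suppose that $\phi:S^m\to G$ extends to $\Psi:D^{m+1}\to H_p$. Let $\widetilde\Psi_u$ be the lift fixing $p$. It commutes with translation by $e$, since it does so for $u\in S^m$. Restricting to $\partial\widetilde V$ gives a family $\psi_u$ parametrized by $D^{m+1}/S^m=S^{m+1}$.

The loops $\widetilde\Psi_u\sigma_q$ define a map $D^{m+1}\times Q\to\mathcal L$. Its boundary has two parts, and each is a cycle relative to $\Omega D$. Hence $J_a(\phi)=\pm I_a(F)$, where
$$F:S^{m+1}\times\partial Q\to\mathcal L,\qquad F(u,q)=\psi_u\sigma_q .$$
We show that $F$ is homotopic to a family independent of $q$. Since $m+1<d$, this gives $I_a(F)=0$.

*Pushing inward.* Let $Y=\partial\widetilde V\setminus\{p-Ae:A=1,2,\dots\}$. Write a loop in $Y$ based at $p$ as $\lambda(s)=(x(s),\vartheta(s))$, with $\vartheta(s)\in S^{n-2}$. For $0\le\epsilon\le\frac12$, let $\Pi_\epsilon\lambda$ be the path
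$$s\mapsto(x(s),(1-\epsilon s)\vartheta(s)),$$
followed by the radial segment back to $p$.

For $\epsilon>0$ this loop satisfies (L1). Indeed, the radius is strictly monotone on each of its two pieces. A violation involving both pieces would force $\lambda(s)=p-Ae$ for some $A\ge1$. So $\Pi_\epsilon$ maps $\Omega Y$ to $\mathcal L$.

The loops of $F$ lie in both $\Omega Y$ and $\mathcal L$. Varying $\epsilon$ gives $F\simeq\Pi_{1/2}F$ in $\mathcal L$. We may therefore deform $F$ freely in $\Omega Y$ before applying $\Pi_{1/2}$.

*Deforming in $Y$.* Since $\psi_u$ fixes each point of $p+\mathbb Ze$, it maps $\partial\widetilde V\cap\{x\ge0\}$ into $Y$. Before applying $\psi_u$, slide $\sigma_q$ to $\sigma_q+te$, keeping it joined to $p$ by the segment $[p,p+te]$. For a large integer $t$, all the loops $\psi_u(\sigma_q+te)$ lie in $\{x\ge0\}$.

Now apply the deformation retraction of $Y$ that replaces $x$ by $\min(x,0)$. This shows that $F$ is homotopic in $\Omega Y$ to a family of the form
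$$\omega_u\cdot\lambda_{u,q}\cdot\omega_u^{-1}.$$
Here $\omega_u$ lies in $\{x\le0\}$ and does not depend on $q$, while $\lambda_{u,q}$ lies in $\{x=0\}$.

*Removing the dependence on $q$.* Apply $\Pi_{1/2}$. The piece coming from $\lambda_{u,q}$ is a path in the ball $\{0\}\times\varrho D^{n-1}$, where $\varrho$ is the radius at its starting point. Its endpoints do not depend on $q$. Deform it linearly, inside this ball, to the segment joining its endpoints.

This deformation preserves (L1). The whole loop lies in $\{x\le0\}$, so in a violation $\gamma(t)=\gamma(s)+Ae$ the point $\gamma(s)$ has $x\le-1$. Thus $s$ is not on the moving piece. If $t$ is on that piece, then $s$ comes before it. So $\gamma(s)$ has radius greater than $\varrho$, while $\gamma(t)$ has radius at most $\varrho$, a contradiction.

The resulting family is independent of $q$. $\square$

**Proof of Theorem B.** By Corollary 4.3 and Proposition 5.1, $\Lambda$ injects into $\pi_mH_p$. Evaluation is a fibre bundle $\mathrm{Homeo}(V)\to\partial V$ with fibre $H_p$, and $\pi_{m+1}(S^1\times S^{n-2})$ is a finitely generated abelian group. So the kernel of $\Lambda\to\pi_m\mathrm{Homeo}(V)$ is finitely generated. It lies in the span of finitely many basis elements of $\Lambda$. The remaining basis elements span the required subgroup. $\square$

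## 6. Negatively curved manifolds

Let $X$ be the universal cover of $M$, let $\pi$ be the deck group, and let $\overline X$ be the visual compactification for $g_0$. The stabilizer of the axis of a nontrivial deck transformation is infinite cyclic, and $\pi$ has trivial centre.

Choose a generator $\tau$ of such a stabilizer that preserves orientation. If $M$ is orientable, any choice works. Otherwise one exists by the Chebotarev theorem for geodesic flows [PP]: every conjugacy class in a finite quotient of $\pi$ is represented by a primitive closed geodesic.

We use two standard facts.

* **(F1)** The compactification $\overline X$ is the same for all metrics in $\mathcal M(M)$. Quasi-geodesic rays with uniform constants that converge on compact sets converge uniformly as maps $[0,\infty]\to\overline X$. Sequences at bounded distance from each other have the same limits in $\partial X$. These are consequences of the Morse lemma; see [BH, III.H].
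* **(F2)** For each $g\in\mathcal M(M)$, the normal exponential map of the $g$-axis of $\tau$ is a diffeomorphism onto $X$. It extends to a homeomorphism from the fibrewise radial compactification of the normal bundle onto $\overline X\setminus\{\tau^\pm\}$, where $\tau^\pm$ are the endpoints of the axis. See [FO, §2].

### Frames

A *frame* is a triple $\mathfrak f=(g,c,\nu)$, where:

* $g\in\mathcal M(M)$;
* $c:\mathbb R\to X$ is a $g$-geodesic with $c(x+1)=\tau c(x)$;
* $\nu(x):\mathbb R^{n-1}\to c'(x)^\perp$ is a smooth, $\tau$-equivariant family of orientation-preserving isometries.

Let $\mathcal F$ be the space of frames, with the $C^\infty$ topology.

Closed geodesics in negative curvature are nondegenerate. By the implicit function theorem, the axis therefore varies continuously with $g$. Normal framings extend to nearby axes by projection and Gram–Schmidt. So $\mathcal F\to\mathcal M(M)$ is a principal bundle with group $\mathbb R\ltimes C^\infty(S^1,SO(n-1))$. Its fibre is homotopy equivalent to $SO(n-1)\times\Omega SO(n-1)$. This space has finitely many components, and its homotopy groups are finitely generated and abelian.

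By (F2), a frame determines an equivariant homeomorphism $\mathcal E_{\mathfrak f}:\widetilde V\to\overline X\setminus\{\tau^\pm\}$. On the interior it is given by
$$\mathcal E_{\mathfrak f}(x,\vartheta)=\exp^g_{c(x)}\frac{\nu(x)\vartheta}{1-|\vartheta|^2}.$$
It is jointly continuous in $\mathfrak f$ and $(x,\vartheta)$. At boundary points this follows from (F1), because geodesic rays of nearby metrics are uniform quasi-geodesics.

Fix a frame $\mathfrak f_0$ over $g_0$, and write $\mathcal E_0=\mathcal E_{\mathfrak f_0}$. Passing to the quotient, $\mathfrak f\mapsto\mathcal E_0^{-1}\mathcal E_{\mathfrak f}$ defines a continuous map
$$\Theta:\mathcal F\to\mathrm{Homeo}(V).$$

Let $\mathcal G\subset\mathrm{Homeo}(M)$ be the group of homeomorphisms homotopic to the identity. It is a union of path components. Each $\phi\in\mathcal G$ has a unique lift $\hat\phi$ that commutes with $\pi$. This lift depends continuously on $\phi$, and its displacement is bounded, locally uniformly in $\phi$. By (F1), it extends by the identity to $\partial X$. So $\phi\mapsto\mathcal E_0^{-1}\hat\phi\,\mathcal E_0$ defines a continuous homomorphism
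$$\Theta':\mathcal G\to\mathrm{Homeo}(V).$$
If $\phi$ is a diffeomorphism, then $\hat\phi_*\mathfrak f_0$ is a frame over $\phi_*g_0$. Naturality of the exponential map gives
$$\Theta(\hat\phi_*\mathfrak f_0)=\Theta'(\phi).\tag{3}$$

### Implanting the solid torus

Since $\tau$ preserves orientation, there is a smooth embedding $\iota:V\to M$ whose core represents $\tau$. Let $\tilde\iota:\widetilde V\to X$ be a lift that takes translation by $e$ to $\tau$. Then $\mathcal E_0^{-1}\tilde\iota$ descends to an embedding $\iota':V\to\operatorname{int}V$ that induces the identity on $\pi_1$.

Homotopic embedded circles are isotopic when $n\ge4$, and tubular neighbourhoods are unique. So, after reparametrizing $\iota$ by an orthogonal bundle automorphism, we may assume that $\iota'$ is isotopic through embeddings to $\mathrm{id}_V$.

Extension by the identity gives a homomorphism $\iota_*:\mathrm{Diff}_\partial(V)\to\mathrm{Diff}(M)$. Its image lies in $\mathcal G$, because $\iota_*\phi$ has a lift commuting with $\pi$.

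**Lemma 6.1.** *The composite $\Theta'\iota_*$ and the inclusion $\mathrm{Diff}_\partial(V)\to\mathrm{Homeo}(V)$ induce the same map on $\pi_m$.*

*Proof.* Let $\phi$ range over a compact family. The lift of $\iota_*\phi$ acts as a copy of $\tilde\phi$ on each $\pi$-translate of the tube $\tilde\iota(\widetilde V)$, and as the identity elsewhere. These tubes form a locally finite family.

The group $\langle\tau\rangle$ freely permutes the tubes other than $\tilde\iota(\widetilde V)$. Indeed, suppose that a nontrivial power of $\tau$ preserves $\alpha\tilde\iota(\widetilde V)$, where $\alpha\in\pi$. Then $\alpha$ preserves the axis of $\tau$, so $\alpha\in\langle\tau\rangle$.

We remove the action on these other tubes by the Alexander trick. For $0<t\le1$, let $\tilde\phi_t(\zeta)=t\,\tilde\phi(\zeta/t)$ on $t\widetilde V$, extended by the identity to $\widetilde V$. Let $\tilde\phi_0=\mathrm{id}$. If $\tilde\phi$ moves points by at most $C$, then $\tilde\phi_t$ moves them by at most $tC$. So this is an isotopy, and it depends continuously on $\phi$.

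Perform this isotopy on one tube in each free $\langle\tau\rangle$-orbit, and extend it $\tau$-equivariantly. Leave the action on $\tilde\iota(\widetilde V)$ unchanged. Since $\tilde\iota$ is Lipschitz, the resulting isotopy of $X$ has uniformly bounded displacement. By (F1), it extends by the identity to $\partial X$.

Conjugating by $\mathcal E_0$ gives a based homotopy from $\Theta'\iota_*\phi$ to the extension of $\phi$ by the identity along $\iota'$. The isotopy from $\iota'$ to $\mathrm{id}_V$ completes the proof. $\square$

**Proof of Theorem A.** Let $\Lambda\cong\mathbb Z^\infty$ be the subgroup given by Theorem B. By Lemma 6.1, $\Theta'\iota_*$ is injective on $\Lambda$. So $\Lambda$ injects into $\pi_m\mathcal G\subset\pi_m\mathrm{Homeo}(M)$, and this map factors through $\pi_m\mathrm{Diff}(M)$. This proves part 2.

By (3), $\Theta'\iota_*$ also factors through the map
$$\mathrm{Diff}_\partial(V)\to\mathcal F,\qquad\phi\mapsto(\widehat{\iota_*\phi})_*\mathfrak f_0 .$$
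So $\Lambda$ injects into $\pi_m(\mathcal F,\mathfrak f_0)$. Now use the exact sequence of the bundle $\mathcal F\to\mathcal M(M)$.

If $m\ge1$, the kernel of $\pi_m\mathcal F\to\pi_m\mathcal M(M)$ is a finitely generated abelian group. Hence the image of $\Lambda$ in $\pi_m(\mathcal M(M),g_0)$ contains $\mathbb Z^\infty$.

If $m=0$, that is, $n=4$ and $k=1$, the map $\pi_0\mathcal F\to\pi_0\mathcal M(M)$ is finite-to-one. Hence $\pi_0\mathcal M(M)$ is infinite. This proves part 1. $\square$

All the metrics in these families are isometric to $g_0$. So part 1 also holds for every $\mathrm{Diff}(M)$-invariant subspace of $\mathcal M(M)$ containing $g_0$, such as a space of metrics with prescribed pinching.
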